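\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\slope}{slope}

\title[Rectifiable Reifenberg in Carnot Groups]{Rectifiable Reifenberg in Carnot Groups and the Converse of the Geometric Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

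\begin{document}
\begin{abstract}
In Euclidean space, rectifiability and uniform rectifiability are both characterized by square summability of Jones' $\beta$-numbers. In the Heisenberg groups $\HH^n$ with $n\geq 2$, Chousionis, Li and Young proved one direction: the vertical $\beta$-numbers of an intrinsic Lipschitz graph satisfy a Carleson condition, called the geometric lemma.

We prove the other direction. Successive Reifenberg approximations need not be related by Lipschitz maps in this setting. We control them instead by integrating a uniformly positive form along the family of approximations, following an idea of Edelen, Naber and Valtorta.

Our results hold in every Carnot group, for vertical planes of every codimension. A Radon measure with bounded square function is carried, up to a controlled amount of mass, by an intrinsically rectifiable set of bounded Hausdorff measure. An Ahlfors regular set satisfying the geometric lemma has a corona decomposition. In codimension one in $\HH^n$, $n\geq2$, this gives the full analogues of the characterizations of David--Semmes and of Tolsa and Azzam--Tolsa.
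\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a Carnot group with Lie algebra $V_1\oplus\dots\oplus V_s$, where $V_1=\R^N$. Let $d$ be its Carnot--Carath\'eodory distance, $q$ its homogeneous dimension, and $\pi:G\to\R^N$ the projection onto the first layer. Fix $1\leq m\leq N$ with $k=q-m>0$. A \emph{vertical plane} of codimension $m$ is a set $W=\pi^{-1}(\Pi)$, with $\Pi\subseteq\R^N$ an affine subspace of codimension $m$. It has Hausdorff dimension $k$, and $\dist(y,W)=\dist(\pi(y),\Pi)$. For a Radon measure $\mu$ we set, as in \cite{CLY1},
\begin{equation}\label{e:beta}
\beta(x,r)^2=\beta_\mu(x,r)^2=\inf_W\ r^{-k-2}\int_{B_r(x)}\dist(y,W)^2\,d\mu(y)\,,
\end{equation}
where $W$ runs over the vertical planes of codimension $m$.

For $G=\R^N$ these are the $L^2$ Jones numbers, and their meaning is well understood. David and Semmes \cite{DS} proved that an Ahlfors regular set satisfies a Carleson condition for $\beta^2$ if and only if it has a corona decomposition by Lipschitz graphs. Tolsa \cite{T} and Azzam--Tolsa \cite{AT} characterized rectifiability by the finiteness of $\int_0^1\beta^2\,dr/r$. Effective versions were proved in \cite{NV,ENV1}, building on the parametrizations of \cite{R,Toro,DT}. There is also a corona theorem in parabolic space \cite{BHHLN}.

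Less is known in the Heisenberg groups. For $m=1$ and $n\geq2$, Chousionis, Li and Young \cite{CLY1} proved the Carleson condition for intrinsic Lipschitz graphs in $\HH^n$. In the opposite direction, Chousionis--F\"assler--Orponen \cite{CFO} and F\"assler--Orponen--Rigot \cite{FOR} find intrinsic Lipschitz graphs in a regular set from a weak condition on the $\beta$-numbers, provided the set also has big vertical projections; see the recent summary in \cite[Remark 6.17]{CFZ}. In higher codimension, even a set which is Reifenberg flat with vanishing constant can have zero or infinite measure \cite{K}, see also \cite{AY1}. Antonelli and Young \cite{AY2} compute the measure of almost every fiber of a map $\HH^n\to\R^{2n}$ using square sums of $\beta$-numbers of the map. Approximation by horizontal planes is a separate question, for which we refer to \cite{FPZ,CFZ}.

As far as we know, it has been open whether square summability of \eqref{e:beta} is enough on its own. The Euclidean proofs use either bi-Lipschitz estimates between successive approximations, or Littlewood--Paley theory for a graphing function. Neither carries over directly: a horizontal displacement of a vertical plane is usually not Lipschitz for $d$, and the intrinsic gradient of a graph is nonlinear. We show that square summability is nevertheless enough. To state this we need some terminology. We write $\nabla_H=(X_1,\dots,X_N)$ for the horizontal gradient in a left-invariant orthonormal frame.

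\begin{definition}[Graphs and Rectifiable Sets]\label{d:graph}
\ 
\begin{enumerate}
\item For $0<\theta<1$, a \emph{$\theta$-graph} is the zero set $\Gamma$ of a map $u:G\to\R^m$ such that $u-L\circ\pi$ is $\theta$-Lipschitz, for some linear $L:\R^N\to\R^m$ with $LL^T=\mathrm{Id}$.
\item A set is \emph{rectifiable} if, outside an $\cH^k$-null set, it is covered by countably many sets $f^{-1}(0)$. Here each $f$ is a continuous $\R^m$-valued map on an open set, and $\nabla_Hf$ is continuous and of rank $m$.
\end{enumerate}
\end{definition}

\begin{remark}
Points $x,y$ of a $\theta$-graph satisfy the cone condition
\begin{equation}\label{e:cone}
|L\pi(x^{-1}y)|\leq\theta\, d(x,y)\,.
\end{equation}
If $m=1$ and $L=\langle v,\cdot\rangle$, then each line $t\mapsto y\exp(tv)$ meets $\Gamma$ exactly once, so $\Gamma$ is an entire intrinsic Lipschitz graph. Conversely, by McShane's theorem every set satisfying \eqref{e:cone} with $m=1$ lies in a $\theta$-graph. For the description of intrinsic Lipschitz graphs as level sets in higher codimension, see \cite{V}.
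\end{remark}

\begin{remark}
For $m=1$, and for $m\leq n$ in $\HH^n$, part (2) is the notion of rectifiability of Franchi, Serapioni and Serra Cassano \cite{FSSC1,FSSC2}.
\end{remark}

Our first main result makes no density or doubling assumption on $\mu$.

\begin{theorem}[Rectifiable Reifenberg in Carnot Groups]\label{t:main}
Let $\mu$ be a Radon measure on $G$, let $E$ be a subset of a unit ball, and let $M>0$. Assume that for each $x\in E$ there is $r_x\in[0,1]$ with
\begin{equation}\label{e:dini}
\int_{r_x}^4\beta(x,r)^2\,\frac{dr}{r}\leq M\,.
\end{equation}
Then there are a rectifiable Borel set $K$ and a countable set $\cC\subseteq E$ such that
\begin{equation}\label{e:main}
\cH^k(K)+\sum_{x\in\cC}r_x^k\leq C(G)\,,\qquad
\mu\Big(E\setminus\Big(K\cup\bigcup_{x\in\cC}B_{r_x}(x)\Big)\Big)\leq C(G)\,M\,.
\end{equation}
If every $r_x$ is positive, one can take $K=\emptyset$.
\end{theorem}

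The second result concerns \emph{$k$-regular} sets. These are the closed sets $E$ for which $\mu=\cH^k|_E$ satisfies $C_0^{-1}r^k\leq\mu(B_r(x))\leq C_0r^k$ for all $x\in E$ and $r>0$. Such a set has dyadic cubes \cite{Ch}, which form nested Borel partitions $\cD_j$ of $E$, $j\in\mathbb Z$. A cube $Q\in\cD_j$ has diameter at most $\ell(Q)=10^{-j}$, and a center $x_Q$ with $E\cap B_{2\kappa\ell(Q)}(x_Q)\subseteq Q$, where $\kappa=\kappa(G,C_0)\in(0,1]$. Cubes of different generations are regarded as distinct. We put $2Q=\{y\in E:\dist(y,Q)\leq\ell(Q)\}$.

A \emph{stopping region} is a family $\cT$ of cubes with a largest element, its \emph{top}. It contains every cube between one of its members and the top, and it contains either all or none of the children of each member.

\begin{definition}[Geometric Lemma and Corona Decomposition]
A $k$-regular set $E$ satisfies the \emph{geometric lemma} if there is $C_1$ with
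\begin{equation}\label{e:glem}
\int_{B_\rho(p)}\int_0^\rho\beta(x,r)^2\,\frac{dr}{r}\,d\mu(x)\leq C_1\rho^k\qquad\text{for all }p\in E,\ \rho>0\,.
\end{equation}
It has a \emph{corona decomposition by $\theta$-graphs} if there is $C_2$ such that the subcubes of any given cube can be partitioned into bad cubes and stopping regions, with the following properties.
\begin{enumerate}
\item The bad cubes and tops contained in any cube $R$ satisfy $\sum\mu(Q)\leq C_2\,\mu(R)$.
\item For each region $\cT$ there is a $\theta$-graph $\Gamma$ with $\dist(y,\Gamma)\leq\theta\,\ell(Q)$ for all $Q\in\cT$ and $y\in 2Q$.
\end{enumerate}
\end{definition}

\begin{theorem}[Converse of the Geometric Lemma]\label{t:corona}
A $k$-regular subset of $G$ which satisfies the geometric lemma has a corona decomposition by $\theta$-graphs for every $\theta\in(0,1)$. The constant $C_2$ depends only on $G,C_0,C_1,\theta$.
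\end{theorem}

\begin{remark}
Neither theorem requires the vertical planes to have complementary subgroups. In $\HH^n$ they therefore cover all $1\leq m\leq 2n$, that is, every proper homogeneous subgroup which is not horizontal.
\end{remark}

The proofs rest on an idea of Edelen, Naber and Valtorta \cite{ENV2}. They regard the Reifenberg approximations as a homotopy. A closed form which is uniformly positive on the approximations has constant integral along this homotopy, and this bounds their volume without any Lipschitz parametrization.

Here we take the approximations $S_t$ to be level sets, and integrate the contraction $\Omega$ of the volume form with $m$ horizontal directions. This form need not be closed, but the resulting error is quadratic in $\beta$. The same computation bounds the amount by which horizontal area exceeds $\int_{S_t}\Omega$. Hence $S_t$ remains almost calibrated by $\Omega$ on average, and its tangent planes rarely turn.

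The remaining ingredients are adapted from the Euclidean theory. Stopping on angles is due to David and Semmes \cite{DS}, and the treatment of balls where $\mu$ concentrates in lower dimension follows \cite{NV,ENV1}. That the error for vertical curves is quadratic is already visible in \cite{K,AY2}.

\subsection{Examples and Applications}

\subsubsection{Discrete Measures}

In applications to singular sets \cite{NV}, the Euclidean theorem is mostly used as a packing estimate. The same estimate now holds in $G$.

\begin{corollary}[Discrete Reifenberg]
Let $E$ be a finite subset of a unit ball, and let the balls $B_{r_x}(x)$, $x\in E$, be disjoint with $0<r_x\leq1$. If $\mu=\sum_{x\in E}r_x^k\delta_x$ satisfies \eqref{e:dini}, then $\sum_{x\in E}r_x^k\leq C(G)(1+M)$.
\end{corollary}

Indeed, $K=\emptyset$ in \eqref{e:main}, and $\mu(B_{r_x}(x))=r_x^k$ for each $x\in\cC$.

\subsubsection{Rectifiability of Measures}

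Call $\mu$ \emph{rectifiable} if $\mu\ll\cH^k$ and $\mu$ is carried by a rectifiable set. Write
\[
\Theta^*(x)=\limsup_{r\to0}r^{-k}\mu(B_r(x))\,,\qquad J(x)=\int_0^1\beta(x,r)^2\,\frac{dr}{r}\,.
\]

\begin{corollary}[Square Function Criterion]\label{c:rect}
Let $\mu$ be a Radon measure on $G$ with $0<\Theta^*<\infty$ and $J<\infty$ at $\mu$-almost every point. Then $\mu$ is rectifiable.
\end{corollary}

The density hypothesis always holds for $\mu=\cH^k|_E$ with $E$ Borel and $\cH^k(E)<\infty$.

\subsubsection{Heisenberg Groups}

Together with \cite{CLY1}, our results give two characterizations.

\begin{corollary}[Characterizations in $\HH^n$]\label{c:heis}
Let $G=\HH^n$ with $n\geq2$, and let $m=1$, so that $k=2n+1$.
\begin{enumerate}
\item A Radon measure with $0<\Theta^*<\infty$ almost everywhere is rectifiable if and only if $J<\infty$ almost everywhere.
\item A $k$-regular set satisfies the geometric lemma if and only if it has a corona decomposition by $\theta$-graphs for some, equivalently every, $\theta\in(0,1)$.
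\end{enumerate}
\end{corollary}

\begin{remark}
The restriction $n\geq2$ is needed in (2), since intrinsic Lipschitz graphs in $\HH^1$ can violate \eqref{e:glem} by \cite{CLY2}.
\end{remark}

\section{Proof of Theorem \ref{t:main}}

Balls are open, $\cN_r(A)$ is the open $r$-neighborhood of $A$, and measures are treated as outer measures. A set is $r$-separated if its points have mutual distances at least $r$. We put $r_j=10^{-j}$. We use exponential coordinates, in which Haar measure $dz$ is Lebesgue measure and the $X_i$ are divergence free.

The infimum in \eqref{e:beta} is attained. It can also be taken over a countable family of planes, so $\beta$ is Borel. The $\beta$-numbers are invariant under left translations, and under dilations if $\mu$ is rescaled as a $k$-dimensional measure. We will often use that
\begin{equation}\label{e:mono}
\beta(x,r)^2\leq(\rho/r)^{k+2}\beta(y,\rho)^2\qquad\text{if }B_r(x)\subseteq B_\rho(y)\,.
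\end{equation}

There are three parameters: $\kappa\in(0,1]$, $\chi\in(0,1)$, and $0<\theta\leq\theta_0=1/(100N)$. Constants $C,c$ depend only on $G$ and $\kappa$, while $C_\chi$ may also depend on $\chi$. The number $\eps=\eps(G,\kappa)$ is fixed in the proof of Lemma \ref{l:volume}. The number $\delta$ is always taken small in terms of $G,\kappa,\chi,\theta$.

\subsection{Comparing Best Planes}

Let $W'$ be a vertical plane of codimension $m+1$. Then $B_{2r}(x)\cap\cN_{2\chi r}(W')$ has Haar measure at most $C\chi^{m+1}r^q$. Taking a maximal $\chi r$-separated set, we see that
\begin{equation}\label{e:thin}
B_r(x)\cap\cN_{\chi r}(W')\ \text{ is covered by }C\chi^{1-k}\text{ balls of radius }\chi r\,.
\end{equation}
We say that $\mu$ is \emph{spread} in $B_r(x)$ if
\[
\mu\big(B_r(x)\setminus\cN_{\chi r}(W')\big)\geq r^k\qquad\text{for every such }W'\,.
\]
When $m=N$ we read $W'=\emptyset$.

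Fix $L$ as in Definition \ref{d:graph}. If $W=\pi^{-1}(\Pi)$ and $\Pi$ is transverse to $L^T\R^m$, then $W$ is the zero set of a unique map $a_W=A_W\circ\pi+\text{const}$ with $A_W$ linear and $A_WL^T=\mathrm{Id}$. We put $\slope W=|A_W-L|$, in operator norm. All other planes have infinite slope. Note that $|a_W|\leq|A_W|\dist(\cdot,W)$ and $\nabla_H^2a_W=0$.

\begin{lemma}\label{l:tilt}
Let $\mu$ be spread in $B_r(x)$, and let $W_1,W_2$ satisfy
\[
\int_{B_r(x)}\dist(y,W_i)^2\,d\mu\leq\eta^2r^{k+2}\,,
\]
with $\eta$ small in terms of $N$ and $\chi$. Then
\[
|\dist(\cdot,W_1)-\dist(\cdot,W_2)|\leq C_\chi\eta\,\big(r+d(x,\cdot)\big)\,.
\]
If one of the planes has slope at most $1$, the same bound holds for $|a_{W_1}-a_{W_2}|$, and $|A_{W_1}-A_{W_2}|\leq C_\chi\eta$.
\end{lemma}
\begin{proof}
Write $W_i=\pi^{-1}(\Pi_i)$. Let $A$ be the set of points of $B_r(x)$ within $2\eta r$ of both planes. By Chebyshev's inequality $\mu(B_r(x)\setminus A)\leq r^k/2$, so $A$ lies in no $\cN_{\chi r}(W')$. We can therefore choose $y_0,\dots,y_{N-m}\in A$ so that each $\pi(y_i)$ is at distance at least $\chi r$ from the affine span of the previous ones.

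Let $p_i$ be the orthogonal projection of $\pi(y_i)$ to $\Pi_1$. For small $\eta$, every $p\in\Pi_1$ is an affine combination of the $p_i$, with coefficients bounded by $C_\chi(1+|p-\pi(x)|/r)$. Since $\dist(p_i,\Pi_2)\leq4\eta r$, we get
\[
\dist(p,\Pi_2)\leq C_\chi\eta\,(r+|p-\pi(x)|)\qquad\text{for }p\in\Pi_1\,.
\]
The same holds with the planes exchanged. Both $\Pi_i$ pass within $2r$ of $\pi(x)$, so the first claim follows.

In particular the angle between the planes is at most $C_\chi\eta$. If $\slope W_1\leq1$, then $\slope W_2\leq2$. As a map on $\R^N$, the difference $a_{W_1}-a_{W_2}$ is invariant under translations by $L^T\R^m$, and on $\Pi_1$ it is bounded by $3\dist(\cdot,\Pi_2)$. This gives the remaining claims.
\end{proof}

For each $x$ and $j$ fix a plane $W_j(x)$ attaining $\beta(x,100r_j)$, and put
\[
a_{j,x}=a_{W_j(x)}\,,\qquad b_j(x)=\beta(x,2000r_j)\,.
\]
Suppose that $\mu$ is spread in $B_{r_j}(x)$ and $b_j(x)\leq\delta$. If $d(x,y)\leq50r_j$ and $i\in\{j-1,j\}$, then $B_{r_j}(x)\subseteq B_{100r_i}(y)\subseteq B_{2000r_j}(x)$. Therefore
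\begin{equation}\label{e:compare}
\text{Lemma \ref{l:tilt} applies to $W_j(x)$ and $W_i(y)$, with $r=r_j$ and $\eta=Cb_j(x)$.}
\end{equation}

\subsection{The Family of Approximations \texorpdfstring{$S_t$}{St}}

\begin{definition}\label{d:tree}
A \emph{tree} is a sequence of sets $U_0\supseteq U_1\supseteq\cdots$, with a point $x_0$ such that $x_0\in U_0\subseteq B_2(x_0)$, which satisfies the following for all $j\geq 0$ and $x\in U_j$:
\begin{enumerate}
\item[(T1)] $\mu$ is spread in $B_{r_j}(x)$,
\item[(T2)] $\sum_{i=0}^jb_i(x)^2\leq\delta^2$,
\item[(T3)] $\dist(x,W_j(x))\leq\eps r_j$,
\item[(T4)] $\slope W_j(x)\leq2\theta$.
\end{enumerate}
Slopes are taken with respect to an $L$ for which $\slope W_0(x_0)=0$. The sets $U_j$ may be empty from some index on.
\end{definition}

Until the end of Section \ref{ss:volume} we fix a tree, and a maximal $r_j$-separated set $\cX_j\subseteq U_j$ for each $j$. We choose the frame so that $L$ is the projection to the first $m$ coordinates. A dot denotes $\partial_t$.

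\begin{lemma}[Construction of the Approximations]\label{l:construction}
There are smooth maps $u_t:G\to\R^m$, $t\geq0$, affine in $t$ on each interval $[j-1,j]$, with the following properties.
\begin{enumerate}
\item $u_0=a_{0,x_0}$, and for $t\in(j-1,j)$ the map $\dot u_t$ has compact support in $\cN_{4r_j}(U_j)\subseteq B_3(x_0)$.
\item If $j\geq 1$, $x\in U_j$ and $t\in[j-1,j]$, then on $B_{10r_j}(x)$ we have
\[
|\nabla_H^l(u_t-a_{j,x})|+|\nabla_H^l\dot u_t|\leq C_\chi b_j(x)\,r_j^{1-l}\,,\qquad 0\leq l\leq s+1\,.
\]
The bound on the first term also holds for $j=t=0$.
\item $|\nabla_Hu_t-L|\leq3\theta$ on $G$.
\item There is a $3\theta$-graph $\Gamma$ such that, for all $j\geq0$, $x\in U_j$ and $y\in B_{10r_j}(x)$,
\[
\dist(y,\Gamma)\leq4\dist(y,W_j(x))+C_\chi\delta r_j\,.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $j\geq1$. Translating and dilating one bump function, we get $\psi_y\in C_c^\infty(B_{4r_j}(y);[0,1])$, $y\in\cX_j$, equal to $1$ on $B_{3r_j}(y)$. Order the finite set $\cX_j$ and put $\varphi_y=\psi_y\prod_{y'<y}(1-\psi_{y'})$. The supports have bounded overlap, so $|\nabla_H^l\varphi_y|\leq Cr_j^{-l}$ for $l\leq s+1$. Also $\sum\varphi_y=1$ on $\cN_{2r_j}(U_j)$. Starting from $u_0=a_{0,x_0}$, define
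\[
g_j=\sum_{y\in\cX_j}\varphi_y\,(a_{j,y}-u_{j-1})\,,\qquad u_t=u_{j-1}+(t-j+1)\,g_j\quad\text{for }t\in[j-1,j]\,.
\]
Then (1) holds, and $u_j=\sum_{y\in\cX_j}\varphi_ya_{j,y}$ on $\cN_{2r_j}(U_j)$.

Let $x\in U_j$. Since $x\in U_{j-1}$, on $B_{10r_j}(x)$ the map $u_{j-1}$ is a combination, by a partition of unity, of maps $a_{j-1,y}$ with $d(x,y)\leq50r_j$. For $j=1$ it is the single map $a_{0,x_0}$. The maps $a_{j,y}$ which enter $g_j$ on this ball have $d(x,y)\leq14r_j$. By \eqref{e:compare}, all these maps differ from $a_{j,x}$ by at most $C_\chi b_j(x)r_j$ on the ball, and their gradients differ by at most $C_\chi b_j(x)$. The product rule gives (2). The case $j=t=0$ is \eqref{e:compare} with $y=x_0$.

On the support of $g_j$, (3) follows from (2) and (T4). Off this support it follows by induction on $j$.

Since $|g_j|\leq C_\chi\delta r_j$, the maps $u_t$ converge uniformly to a map $u$ with $|u-u_j|\leq C_\chi\delta r_j$. By (3), $u-L\circ\pi$ is $3\theta$-Lipschitz. Let $\Gamma=u^{-1}(0)$. Replacing $y$ by $y\exp(-L^Tu(y))$ moves the point a distance $|u(y)|$ and multiplies $|u|$ by at most $3\theta$. Iterating, we find $\dist(y,\Gamma)\leq2|u(y)|$. Together with (2) this gives (4).
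\end{proof}

By (3), each $u_t$ is a submersion, so $S_t=u_t^{-1}(0)$ is a smooth submanifold of codimension $m$. It is a vertical plane for $t=0$, and it agrees with that plane outside $B_3(x_0)$ for all $t$. Let $\sigma_t$ be the Leray measure on $S_t$. This is the weak limit of $\zeta(u_t)\,dz$ as $\zeta\in C_c^\infty(\R^m)$ runs through an approximate identity.

\subsection{Volume and Excess Bounds on \texorpdfstring{$S_t$}{St}}\label{ss:volume}

Write an $m\times N$ matrix near $L$ as $P=(P_0,P_1)$, with $P_0$ square, and define
\[
\Psi_0(P)=\det P_0\,,\qquad\Psi_1(P)=\sqrt{\det PP^T}-\det P_0\,.
\]
For $|P-L|\leq3\theta_0$ we have $\frac12\leq\Psi_0\leq2$. With $B=P_0^{-1}P_1$ we also have
\begin{equation}\label{e:coercive}
\Psi_1(P)=\det P_0\,\Big(\sqrt{\det(\mathrm{Id}+BB^T)}-1\Big)\geq c\,|P_1|^2\,.
\end{equation}

The measure
\[
\nu_t=\Psi_0(\nabla_Hu_t)\,\sigma_t
\]
is the restriction to $S_t$, suitably oriented, of the form $\Omega=\iota_{X_1}\cdots\iota_{X_m}dz$. The bound $\Psi_0\geq\frac12$ says that $\Omega$ is uniformly positive on $S_t$. The measure $\Psi_1(\nabla_Hu_t)\sigma_t$ is the excess of horizontal area over $\Omega$. The following first variation formula is our substitute for Stokes' theorem.

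\begin{lemma}\label{l:variation}
Let $\Psi$ be $\Psi_0$ or $\Psi_1$, and let $\Psi_a^i=\partial\Psi/\partial P^a_i$, all evaluated at $\nabla_Hu_t$. Let $w(z,t)$ be smooth, with compact support in $z$. Then on each interval $[j-1,j]$, summing over repeated indices,
\begin{equation}\label{e:variation}
\frac{d}{dt}\int w\,\Psi\,d\sigma_t=\int\Big(\Psi\,\dot w-\dot u^a\,\Psi^i_a\,X_iw-w\,\dot u^a\,X_i\Psi^i_a\Big)\,d\sigma_t\,.
\end{equation}
\end{lemma}
\begin{proof}
We have $\Psi(gP)=\det(g)\Psi(P)$ for $m\times m$ matrices $g$ near the identity. Differentiating in $g$ gives $\Psi^i_aX_iu^b=\Psi\,\delta_{ab}$. For $\zeta\in C^\infty_c(\R^m)$,
\[
\frac{d}{dt}\int w\Psi\zeta(u)\,dz=\int\Big(\dot w\,\Psi\,\zeta(u)+w\,\Psi^i_a\,(X_i\dot u^a)\,\zeta(u)+w\,\Psi\,\dot u^a\,\partial_a\zeta(u)\Big)\,dz\,.
\]
Integrate the middle term by parts. When $X_i$ falls on $\zeta(u)$ it produces
\[
-w\,\dot u^a\,\Psi^i_a\,(X_iu^b)\,\partial_b\zeta(u)=-w\,\Psi\,\dot u^a\,\partial_a\zeta(u)\,,
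\]
which cancels the last term. This proves \eqref{e:variation} with $\zeta(u)\,dz$ in place of $\sigma_t$. Integrate in $t$ and let $\zeta$ run through an approximate identity.
\end{proof}

The last term of \eqref{e:variation} is bounded by $C|w|e_t$, where $e_t=|\dot u_t|\,|\nabla_H^2u_t|$. By Lemma \ref{l:construction}(2) it is quadratic in the $\beta$-numbers:
\begin{equation}\label{e:quadratic}
e_t\leq C_\chi b_j(x)^2\quad\text{on }B_{10r_j}(x)\,,\qquad\text{for }x\in U_j,\ t\in(j-1,j)\,.
\end{equation}

\begin{lemma}\label{l:volume}
There is a measure $\nu_\infty$ on $G$ such that the following hold.
\begin{enumerate}
\item $\nu_\infty(B_3(x_0))\leq C$.
\item $\nu_t(B_{\kappa r_j/2}(x))\geq c\,r_j^k$ for all $x\in U_j$ and $j\leq t\leq\infty$.
\item $\int\Psi_1(\nabla_Hu_t)\,d\sigma_t\leq C_\chi\delta^2$ for all $t<\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Phi_t$ be the flow, with $\Phi_0=\mathrm{id}$, of the vector field
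\[
Y_t=-\Psi_0^{-1}\,\dot u^a\,(\Psi_0)^i_a\,X_i\,.
\]
This field is horizontal and compactly supported in $B_3(x_0)$, so $\Phi_t$ preserves that ball. Since $|Y_t|\leq C_\chi\delta r_j$ for $t\in(j-1,j)$,
\begin{equation}\label{e:displacement}
d(\Phi_t(z),\Phi_{t'}(z))\leq C_\chi\delta r_j\qquad\text{for }t,t'\geq j-1\,.
\end{equation}
In particular $\Phi_\infty=\lim_{t\to\infty}\Phi_t$ exists. We claim that, for every $z$,
\begin{equation}\label{e:along}
\int_0^\infty e_t(\Phi_t(z))\,dt\leq C_\chi\delta^2\,.
\end{equation}
Let $j$ be any index such that the trajectory meets the support of $g_j$ during $[j-1,j]$. At that time it is within $4r_j$ of some $x\in U_j$. By \eqref{e:displacement}, it stays in $B_{5r_i}(x)$ during $[i-1,i]$, for every $1\leq i\leq j$. Since $x\in U_i$, \eqref{e:quadratic} and (T2) bound the integral over $[0,j]$ by $C_\chi\delta^2$. All other intervals contribute nothing, so \eqref{e:along} follows.

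For $\Psi=\Psi_0$, formula \eqref{e:variation} reads
\[
\frac{d}{dt}\int w\,d\nu_t=\int(\dot w+Y_tw+h_tw)\,d\nu_t\,,\qquad|h_t|\leq Ce_t\,.
\]
Given $f\in C_c^\infty(G)$, define $w$ by
\[
w(\Phi_t(z),t)=f(z)\exp\Big(-\int_0^th_\tau(\Phi_\tau(z))\,d\tau\Big)\,.
\]
Then $\int w\,d\nu_t$ is constant in $t$. By \eqref{e:along}, for small $\delta$,
\begin{equation}\label{e:transport}
\tfrac12\,(\Phi_t)_\sharp\nu_0\leq\nu_t\leq2\,(\Phi_t)_\sharp\nu_0\,.
\end{equation}
Put $\nu_\infty=(\Phi_\infty)_\sharp\nu_0$. Points outside $B_3(x_0)$ are fixed and $S_0$ is a plane, so $\nu_\infty(B_3(x_0))\leq\nu_0(B_3(x_0))\leq C$. This is (1).

For (3), apply \eqref{e:variation} to $\Psi_1$, with a fixed cutoff $w$ equal to $1$ on $B_3(x_0)$. The function $\Psi_1(\nabla_Hu_t)$ vanishes for $t=0$, and it vanishes outside $B_3(x_0)$ for all $t$. Using \eqref{e:transport} and \eqref{e:along},
\[
\int\Psi_1\,d\sigma_t\leq C\int_0^t\!\!\int e_\tau\,d\nu_\tau\,d\tau\leq C\int_{B_3(x_0)}\int_0^\infty e_\tau(\Phi_\tau(z))\,d\tau\,d\nu_0(z)\leq C_\chi\delta^2\,.
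\]

For (2), by \eqref{e:displacement} and \eqref{e:transport} it suffices to show $\sigma_j(B_{\kappa r_j/4}(x))\geq cr_j^k$. Translate $x$ to the origin and rescale so that $r_j=1$. Write $z=(z',z'')$ with $z'=L\pi(z)$. Choose $\gamma=\gamma(G,\kappa)>0$ so that the box $\{|z'|\leq4\gamma,\ |z''|\leq\gamma\}$ lies in $B_{\kappa/4}(0)$, and fix $\eps=\gamma/2$.

By (T3) and (T4), $|a_{j,x}(z)-z'|\leq2\gamma$ on the box. Euclidean derivatives on the box are bounded combinations of horizontal derivatives of order at most $s$. So $u_j$ is $C_\chi\delta$-close to $a_{j,x}$ there in the Euclidean $C^1$ norm. For each $|z''|\leq\gamma$, the map $z'\mapsto z'-u_j(z',z'')$ is then a contraction of $\{|z'|\leq4\gamma\}$. Hence $S_j$ contains a graph over $\{|z''|\leq\gamma\}$ inside the box. On this graph $d\sigma_j=|\det\partial_{z'}u_j|^{-1}dz''\geq c\,dz''$, as required.
\end{proof}

\begin{remark}
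If $X_1,\dots,X_m$ commute, then $\Omega$ is closed and $h_t=0$. In that case \eqref{e:transport} is a local form of the conservation law used in \cite{ENV2}.
\end{remark}

These bounds give the packing estimates on which both theorems rest.

\begin{proposition}[Packing Estimates]\label{p:packing}
Let $\{B_{\kappa\rho_l}(y_l)\}$ be disjoint balls, with $\rho_l=r_{j_l}$ and $y_l\in U_{j_l}$.
\begin{enumerate}
\item We have $\sum_l\rho_l^k\leq C$, with $C$ independent of $\chi$.
\item If in addition $\slope W_{j_l}(y_l)\geq\theta$ and $B_{\kappa\rho_l}(y_l)\cap U_{j_l+1}=\emptyset$ for all $l$, then $\sum_l\rho_l^k\leq C_\chi\theta^{-2}\delta^2$.
\end{enumerate}
Moreover,
\begin{equation}\label{e:carleson}
\sum_{j\geq0}\sum_{x\in\cX_j}\beta(x,100r_j)^2\,r_j^k\leq C\delta^2\,.
\end{equation}
\end{proposition}
\begin{proof}
The balls lie in $B_3(x_0)$, so (1) follows from Lemma \ref{l:volume}(1),(2).

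For (2) we may assume the family is finite. Take an integer $t\geq\max j_l$. The support of $g_i$ misses $B_{\kappa\rho_l/2}(y_l)$ as soon as $i>j_l$ and $8r_i\leq\kappa\rho_l$. This leaves at most $C$ indices $i>j_l$, and each has $|\nabla_Hg_i|\leq C_\chi\delta$. Thus on this ball $\nabla_Hu_t$ is within $C_\chi\delta\leq\theta/2$ of the linear part of $a_{j_l,y_l}$. By \eqref{e:coercive}, $\Psi_1(\nabla_Hu_t)\geq c\theta^2$ there. Now apply Lemma \ref{l:volume}(2),(3).

By Lemma \ref{l:volume}(2), the left side of \eqref{e:carleson} is at most
\[
C\int_{B_3(x_0)}\ \sum_{j\geq0}\ \sum_{x\in\cX_j\cap B_{r_j/2}(z)}\beta(x,100r_j)^2\ d\nu_\infty(z)\,.
\]
For fixed $z$, each generation contributes at most one point $x$. If $y$ is the point contributed by generation $j'$, then by \eqref{e:mono} the term of generation $j\leq j'$ is at most $Cb_j(y)^2$. By (T2) the integrand is at most $C\delta^2$.
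\end{proof}

\subsection{The Covering Argument}

We will use the following selection procedure. Let $A$ be a bounded set, with a radius $\rho(x)\in\{r_0,r_1,\dots\}$ attached to each $x\in A$. For $j=0,1,\dots$ in turn, choose a maximal $r_j$-separated set among the points with $\rho(x)=r_j$ which lie in no ball $B_{\rho(y)}(y)$ chosen earlier. This produces points $y_l$, with radii $\rho_l=\rho(y_l)$, such that
\begin{equation}\label{e:select}
\begin{gathered}
\text{the balls $B_{\rho_l/2}(y_l)$ are disjoint, and}\\
\text{each $x\in A$ lies in some $B_{\rho_l}(y_l)$ with $\rho_l\geq\rho(x)$.}
\end{gathered}
\end{equation}
In this subsection $\kappa=1/20$.

\begin{lemma}\label{l:cover}
There are $\chi=\chi(G)$ and $\delta_1=\delta_1(G,\theta)>0$ with the following property. Let $E$ lie in a ball of radius $r$. Suppose that each $x\in E$ has a radius $0\leq r_x\leq r/\chi$ with $\int_{r_x}^\infty\beta(x,t)^2\,dt/t\leq\delta_1^2$. Then
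\[
E\subseteq Z\cup K\cup\bigcup_{x\in\cC}B_{r_x}(x)\cup\bigcup_lE_l\,,
\]
where:
\begin{enumerate}
\item $\cC\subseteq E$ is countable, and $K\subseteq\{x\in E:r_x=0\}$ lies in a $3\theta$-graph;
\item $\mu(Z)+\cH^k(K)+\sum_{x\in\cC}r_x^k\leq C(G)\,r^k$;
\item each of the countably many sets $E_l\subseteq E$ lies in a ball of radius $s_l$, with $r_x\leq s_l/\chi$ on $E_l$, and $\sum_l s_l^k\leq r^k/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Rescale so that $r=1$. By \eqref{e:mono} we can take $\delta_1=c\delta$ so that (T2) holds whenever $r_x\leq r_j$.

Let $U_0$ be the set of $x\in E$ such that $r_x\leq1$, $\mu$ is spread in $B_1(x)$, and $\dist(x,W_0(x))\leq\eps$. If $U_0$ is nonempty, choose $x_0\in U_0$, and choose $L$ with $\slope W_0(x_0)=0$. Given $U_j$, put
\[
T_j=\{y\in U_j:\slope W_j(y)>\theta\}\,.
\]
Let $U_{j+1}$ consist of the points $x\in U_j$ for which none of the following holds:
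\begin{enumerate}
\item[(a)] $\dist(x,T_j)<r_j$;
\item[(b)] $r_x>r_{j+1}$;
\item[(c)] $\mu$ is not spread in $B_{r_{j+1}}(x)$;
\item[(d)] $\dist(x,W_j(x))>\eps r_{j+1}/2$.
\end{enumerate}
We classify each removed point by the first of these conditions that holds. Points of $E\setminus U_0$ are classified in the same way as (b), (c) or (d), with $j=-1$, according to which of the three conditions defining $U_0$ fails first.

Properties (T1) and (T2) hold by construction. Properties (T3) and (T4) follow from \eqref{e:compare}, by comparing $W_0(x)$ with $W_0(x_0)$ and $W_{j+1}(x)$ with $W_j(x)$. So $\{U_j\}$ is a tree. If $U_0=\emptyset$, only the cases with $j=-1$ occur below.

\emph{Points which are never removed.} Let $K=\bigcap_jU_j$. On $K$ we have $r_x=0$, and $K\subseteq\Gamma$ by Lemma \ref{l:construction}(4). Proposition \ref{p:packing}(1) gives $\#\cX_j\cdot r_j^k\leq C$ for every $j$, so $\cH^k(K)\leq C$.

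\emph{Type (b).} Apply \eqref{e:select} to these points with $\rho(x)=r_{j+1}$. At most $C$ selected points have $j=-1$, and Proposition \ref{p:packing}(1) applies to the others. Hence $\sum\rho_l^k\leq C$. Since $\rho_l<r_{y_l}\leq10\rho_l/\chi$, we can take $\cC=\{y_l\}$.

\emph{Type (c).} The same selection gives balls $B_{\rho_l}(y_l)$ in which $\mu$ is not spread. Again $\sum\rho_l^k\leq C$, with $C$ independent of $\chi$. In each ball there is a plane $W'$ of codimension $m+1$ such that the part outside $\cN_{\chi\rho_l}(W')$ has mass less than $\rho_l^k$. Put that part in $Z$, and cover the rest using \eqref{e:thin}. The new radii, of the form $\chi\rho_l$, have $k$-th powers summing to at most $C\chi$. Fix $\chi=\chi(G)$ so that $C\chi\leq1/4$. By \eqref{e:select}, each remaining point $x$ can be assigned to a new ball with $r_x\leq\rho(x)\leq\rho_l$, as required in (3).

\emph{Type (a).} The sets $T_j$ are disjoint. Apply \eqref{e:select} to their union, with $\rho=r_j$ on $T_j$. By (a), Proposition \ref{p:packing}(2) applies, and gives
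\[
\sum(2\rho_l)^k\leq C_\chi\theta^{-2}\delta^2\leq1/4\,.
\]
A point $x$ of type (a) at stage $j$ lies in some $B_{2\rho_l}(y_l)$ with $\rho_l\geq r_j\geq r_x$. These balls supply the remaining sets $E_l$.

\emph{Type (d).} Let $x$ be such a point with $j\geq0$, and choose $y\in\cX_j$ with $d(x,y)<r_j$. By \eqref{e:compare}, $\dist(x,W_j(y))>\eps r_{j+1}/4$. By Chebyshev's inequality and \eqref{e:carleson}, these points have total mass at most $C\eps^{-2}\delta^2$. If there are points of type (d) with $j=-1$, fix one of them, say $y$. By \eqref{e:compare}, all of them are at distance more than $\eps/2$ from $W_0(y)$, and the same mass bound holds. We add all points of type (d) to $Z$.
\end{proof}

\begin{proposition}\label{p:theta}
Under the hypotheses of Theorem \ref{t:main}, for every $\theta\leq\theta_0$ there are $K\subseteq\{x\in E:r_x=0\}$ and a countable $\cC\subseteq E$ which satisfy \eqref{e:main}, with $C(G,\theta)$ in the second inequality. Outside an $\cH^k$-null set, $K$ is covered by countably many $3\theta$-graphs.
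\end{proposition}
\begin{proof}
Restrict $\mu$ to the unit ball containing $E$, which can only decrease $\beta$. Then $\beta(x,t)^2=(2/t)^{k+2}\beta(x,2)^2$ for $x\in E$ and $t\geq2$. Hence $\int_{r_x}^\infty\beta^2\,dt/t\leq CM$. After multiplying $\mu$ by $\delta_1^2/(CM)$, we can apply Lemma \ref{l:cover} to $E$, then to each $E_l$, and so on.

After $p$ steps, the balls which remain satisfy $\sum s_l^k\leq2^{-p}$. The bounds in Lemma \ref{l:cover}(2) therefore form a geometric series. The points which remain at every step form an $\cH^k$-null set on which $r_x=0$, and we add them to $K$. Undoing the normalization of $\mu$ gives the result.
\end{proof}

\subsection{Rectifiability and Volume Control}

We now pass from graphs with small constant to the rectifiability of Definition \ref{d:graph}. For this we use the Whitney extension theorem in Carnot groups \cite{FSSC1,VP}, in the following form. Let $F$ be compact, and let $x\mapsto L(x)$ be a continuous field of $m\times N$ matrices on $F$. Assume that
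\begin{equation}\label{e:whitney}
|L(x)\pi(x^{-1}y)|=o(d(x,y))\qquad\text{as }d(x,y)\to0\,,
\end{equation}
uniformly for $x,y\in F$. Then there is a continuous $f:G\to\R^m$, with continuous horizontal gradient, such that $f=0$ and $\nabla_Hf=L$ on $F$.

\begin{lemma}\label{l:upgrade}
Let $A$ be a bounded Borel set with $\cH^k(A)<\infty$ and $J<\infty$ on $A$. Then a rectifiable Borel set contains $\mu$-almost all of $A$.
\end{lemma}
\begin{proof}
Fix $\theta$ and $M>0$. As $\rho\to0$, the sets
\[
A_\rho=\Big\{x\in A:\int_0^{4\rho}\beta(x,r)^2\,\frac{dr}{r}\leq M\Big\}
\]
increase to $A$. Cover $A_\rho$ by balls with radii $\rho_l\leq\rho$ and $\sum\rho_l^k\leq C(\cH^k(A)+1)$. Apply Proposition \ref{p:theta}, rescaled, in each ball with $r_x=0$. This covers $A_\rho$ by an $\cH^k$-null set and countably many $3\theta$-graphs, except for a set of mass at most $C(G,\theta)M(\cH^k(A)+1)$. Let $\rho\to0$ and then $M\to0$ along sequences, and do this for a sequence $\theta\to0$. We obtain a Borel $\cH^k$-null set $A_0$ such that, for every integer $p\geq2$, countably many $(1/p)$-graphs cover $\mu$-almost all of $A\setminus A_0$.

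By inner regularity, there is a compact $F\subseteq A\setminus A_0$, omitting arbitrarily little mass, with the following property. For every $p$, it is a finite disjoint union of compact sets, each lying in one $(1/p)$-graph. Let $L_p(x)$ be the linear map of the graph assigned to $x$. It is locally constant on $F$, and by \eqref{e:cone}
\[
\limsup_{F\ni y\to x}\frac{|L_p(x)\pi(x^{-1}y)|}{d(x,y)}\leq\frac1p\,.
\]
The maps $L_p$ take values in the compact set $\{LL^T=\mathrm{Id}\}$, so we can select a limit point $L(x)$ of $L_p(x)$ in a Borel way. Then \eqref{e:whitney} holds for each fixed $x\in F$.

By the theorems of Lusin and Egorov, after omitting arbitrarily little further mass, $L$ is continuous and \eqref{e:whitney} is uniform on a compact subset. Whitney's theorem places this subset in the zero set of a map whose horizontal gradient has rank $m$ near it. Countably many such compact sets, together with $A_0$, cover $\mu$-almost all of $A$.
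\end{proof}

To finish the proof of Theorem \ref{t:main}, let $K'$ and $\cC$ be given by Proposition \ref{p:theta} with $\theta=\theta_0$. Since $r_x=0$ on $K'$, we have $J<\infty$ there. So $K'$ lies in a bounded Borel set $A\subseteq\{J<\infty\}$ with $\cH^k(A)=\cH^k(K')$. Let $K$ be the intersection of $A$ with the set given by Lemma \ref{l:upgrade}. Then \eqref{e:main} holds. If every $r_x$ is positive, then $K'$ is empty and we take $K=\emptyset$. \qed

\begin{proof}[Proof of Corollary \ref{c:rect}]
By the standard density theorems, $\Theta^*<\infty$ implies $\mu\ll\cH^k$, and $\Theta^*>0$ implies that $\mu$ is carried by a Borel set of $\sigma$-finite $\cH^k$ measure. Now apply Lemma \ref{l:upgrade}.
\end{proof}

\section{Proof of Theorem \ref{t:corona}}

In this section constants may depend on $C_0$, and $\kappa$ is the constant of the dyadic cubes. It suffices to construct a decomposition by $3\theta$-graphs for each $\theta\leq\theta_0$.

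By \eqref{e:thin}, $\mu(B_r(x)\cap\cN_{\chi r}(W'))\leq C\chi r^k$. So we can fix $\chi$, and multiply $\mu$ by a constant, so that $\mu$ is spread in every ball centered on $E$. Put $\beta(Q)=\beta(x_Q,3000\,\ell(Q))$. By \eqref{e:mono} and \eqref{e:glem},
\begin{equation}\label{e:cubes}
\sum_{Q\subseteq R}\beta(Q)^2\mu(Q)\leq CC_1\,\mu(R)\qquad\text{for every cube }R\,.
\end{equation}
Choose $\delta_1=c\delta$ so that $\sum_{i\leq j}\beta(Q_i)^2\leq\delta_1^2$ implies (T2) at $x$, whenever $x\in Q_i\in\cD_i$ for $0\leq i\leq j$.

\subsection{The Stopping Regions}

Let $R$ be a cube. If $\beta(R)>\delta_1$, declare $R$ bad. Otherwise rescale so that $\ell(R)=1$, and measure slopes relative to $W_0(x_R)$. We build a region $\cT$ with top $R$. For $Q\in\cT\cap\cD_j$, add all children of $Q$ to $\cT$ unless one of the following holds:
\begin{enumerate}
\item[(a)] $\slope W_j(x_Q)>\theta$;
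\item[(b)] some child $Q'$ of $Q$ has $\sum_{Q'\subseteq Q''\subseteq R}\beta(Q'')^2>\delta_1^2$.
\end{enumerate}
Start this procedure at the given cube. Restart it at each child of a bad cube, and at each child of a minimal cube of a region. This partitions all the subcubes.

Fix a region $\cT$, and let $U_j$ be the union of the cubes in $\cT\cap\cD_j$. We check that $\{U_j\}$ is a tree with $x_0=x_R$. Properties (T1) and (T2) are clear, and (T4) follows from (a) and \eqref{e:compare}.

Let $x\in U_j$ and $y\in E\cap B_{3r_j}(x)$, and put $\tau=\min\{1,\dist(y,W_j(x))/r_j\}$. Integrating over $B_{\tau r_j/2}(y)$ and using regularity gives $\tau^{k+2}\leq C\delta^2$. Hence
\[
\dist(y,W_j(x))\leq C\delta^{2/(k+2)}r_j\,.
\]
For small $\delta$ this gives (T3). With Lemma \ref{l:construction}(4), it also gives a $3\theta$-graph $\Gamma$ such that $\dist(y,\Gamma)\leq\theta\,\ell(Q)$ for all $Q\in\cT$ and $y\in2Q$.

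\subsection{Packing of the Tops}

The minimal cubes $Q$ of $\cT$ are disjoint, so the balls $B_{\kappa\ell(Q)}(x_Q)$ are disjoint. If $Q\in\cD_j$, its ball misses $U_{j+1}$. By Proposition \ref{p:packing}(2), the minimal cubes of type (a) satisfy
\[
\sum\mu(Q)\leq C\theta^{-2}\delta^2\mu(R)\leq\tfrac12\mu(R)\,.
\]
Let $\cT^+$ consist of $\cT$ and the children of its minimal cubes. For a minimal cube $Q$ of type (b) we have $\mu(Q)\leq C\mu(Q')$, and the cubes $Q'$ are disjoint. So the minimal cubes of type (b) satisfy
\[
\sum\mu(Q)\leq C\delta_1^{-2}\sum_{Q''\in\cT^+}\beta(Q'')^2\mu(Q'')\,.
\]
Each cube belongs to at most two of the families $\cT^+$. A bad cube satisfies $\mu(Q)\leq\delta_1^{-2}\beta(Q)^2\mu(Q)$.

Let $R_0$ be a bad cube or a top. Let $\Sigma_p$ be the finite sum of $\mu(Q)$ over the bad cubes and tops inside $R_0$ of generation at most $p$. Each of these, other than $R_0$, is a child of a bad cube or of a minimal cube. The estimates above and \eqref{e:cubes} give
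\[
\Sigma_p\leq\mu(R_0)+\tfrac12\Sigma_p+CC_1\delta_1^{-2}\mu(R_0)\,.
\]
Absorb the middle term and let $p\to\infty$. For an arbitrary cube $R$, sum this bound over the maximal bad cubes and tops contained in $R$. This proves Theorem \ref{t:corona}. \qed

\section{Proof of Corollary \ref{c:heis}}

Let $G=\HH^n$ with $n\geq2$, and let $m=1$. Corollary \ref{c:rect} and Theorem \ref{t:corona} give one direction of each statement. For the other direction we use two published facts. Every entire intrinsic Lipschitz graph in $\HH^n$ is $k$-regular \cite{FS}, and it satisfies \eqref{e:glem} \cite{CLY1}. In both cases the constants depend only on $n$ and the Lipschitz constant. These facts apply to every $\theta$-graph.

It remains to transfer $\beta$-numbers from a graph to a nearby measure. The corresponding Euclidean steps are in \cite{DS,T}.

\begin{lemma}\label{l:transfer}
Let $\Gamma$ be $k$-regular, let $\sigma=\cH^k|_\Gamma$, and let $F\subseteq\Gamma$ be closed and nonempty. Write $D=\dist(\cdot,F)$. Assume that $\mu(B_\rho(z))\leq\lambda\rho^k$ for all $z\in F$ and $\rho>0$. If $D(x)\leq r$, then
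\[
\beta_\mu(x,r)^2\leq C\lambda\,\beta_\sigma(x,5r)^2+Cr^{-k-2}\int_{B_r(x)}D^2\,d\mu\,,
\]
where $C$ depends only on $k$ and the regularity constant of $\Gamma$.
\end{lemma}
\begin{proof}
Let $h$ be the distance to a plane attaining $\beta_\sigma(x,5r)$. Put
\[
h_*(y)=\min\{h(z):z\in\Gamma,\ d(y,z)\leq2D(y)\}\,,
\]
so that $h\leq h_*+2D$. Fix $\tau>0$, and let $y\in B_r(x)$ satisfy $h_*(y)>\tau$. If $D(y)>0$, put $\rho=2D(y)$. Otherwise choose $0<\rho<r$ so that $h>\tau$ on $B_\rho(y)$. In both cases
\[
\Gamma\cap B_\rho(y)\subseteq B_{5r}(x)\cap\{h>\tau\}\,,\qquad\mu(B_{5\rho}(y))\leq C\lambda\rho^k\leq C\lambda\,\sigma(B_\rho(y))\,.
\]
The Vitali covering lemma gives
\[
\mu(B_r(x)\cap\{h_*>\tau\})\leq C\lambda\,\sigma(B_{5r}(x)\cap\{h>\tau\})\,.
\]
Multiply by $\tau$ and integrate in $\tau$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:heis}(1)]
Let $\mu$ be rectifiable. The claim is local, so we may assume that $\mu$ is finite. Let $f$ be as in Definition \ref{d:graph}(2), let $p$ be a point of its domain, and put $v=\nabla_Hf(p)/|\nabla_Hf(p)|$. The function $f/|\nabla_Hf(p)|-\langle v,\pi\rangle$ is $\frac12$-Lipschitz near $p$. By McShane's theorem, $f^{-1}(0)$ lies in a $\frac12$-graph near $p$. So $\mu$ is carried by countably many $\frac12$-graphs.

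Let $\Gamma$ be one of them, and let $\sigma=\cH^k|_\Gamma$. The closed sets
\[
F=\{z\in\Gamma:\mu(B_\rho(z))\leq\lambda\rho^k\text{ for all }\rho>0\}\,,\qquad\lambda=1,2,\dots,
\]
cover $\mu$-almost all of $\Gamma$. Fix one of them. By Fubini's theorem and the regularity of $\Gamma$,
\[
\int_F\int_0^1r^{-k-2}\int_{B_r(x)}D^2\,d\mu\,\frac{dr}{r}\,d\sigma(x)\leq C\int_{\{D>0\}}D(y)^2\int_{D(y)}^\infty\frac{dr}{r^3}\,d\mu(y)\leq C\mu(G)\,.
\]
Lemma \ref{l:transfer} and \eqref{e:glem} for $\Gamma$ now give $J<\infty$ at $\sigma$-almost every point of $F$. Since $\mu\ll\cH^k$, the same holds $\mu$-almost everywhere on $F$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:heis}(2)]
Suppose that $E$ has a corona decomposition by $\theta$-graphs. For a cube $Q$ put $\tilde\beta(Q)=\sup_{x\in Q}\beta_\mu(x,\ell(Q))$. By \eqref{e:mono}, it suffices to prove
\[
\sum_{Q\subseteq R_0}\tilde\beta(Q)^2\ell(Q)^k\leq C\,\ell(R_0)^k\qquad\text{for every cube }R_0\,.
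\]
Since $\tilde\beta\leq C$, the bad cubes contribute at most this much.

Let $\cT$ be a region with top $R$ and graph $\Gamma$. Apply Lemma \ref{l:transfer} with $F=\Gamma$, and then use \eqref{e:mono}. For $Q\in\cT$ with $\ell=\ell(Q)$ we obtain
\[
\tilde\beta(Q)^2\ell^k\leq C\int_{B_{3\ell}(x_Q)}\int_{10\ell}^{20\ell}\beta_\sigma(z,t)^2\,\frac{dt}{t}\,d\sigma(z)+C\int_{2Q}\frac{D^2}{\ell^2}\,d\mu\,.
\]
Within each generation the domains of integration have bounded overlap. So the first terms sum over $\cT$ to at most $C\ell(R)^k$, by \eqref{e:glem} for $\Gamma$. Since $D\leq\ell(Q)$ on $2Q$, the second terms form a geometric series at each point, and they sum to at most $C\mu(2R)$. Summing over the tops finishes the proof.
\end{proof}

\end{document}
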